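\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\PER}{PER}
\newcommand{\EE}{\mathbf{E}\,}
\newcommand{\CC}{\mathbb{C}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\title{Zeros and Approximation of Permanents and Hafnians\\ of Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be an $n\times n$ matrix of independent standard complex Gaussians and let $J$ be the matrix of all 1s. We prove that, with probability tending to 1, the largest modulus of a zero of $\mu\mapsto\per(W+\mu J)$ is $(1+o(1))\sqrt{(\ln n)/n}$, and that for $|\mu|\geq(1+\epsilon)\sqrt{(\ln n)/n}$ the permanent can be approximated within any inverse polynomial relative error in deterministic polynomial time. The best previous bound, for the zeros and for the algorithm alike, was of order $n^{-1/3}$ up to logarithmic factors. For arbitrary independent sub-Gaussian entries, we show that the zeros are asymptotically bounded by the largest modulus of a row or column average of $W$. We also treat hafnians and multi-dimensional permanents.
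\end{abstract}

\section{Main results: permanents}\label{sec1}

We study the average-case complexity of approximating the permanent of a random matrix whose entries have a small non-zero mean. The question comes from quantum computing \cite{AA13}, \cite{EM18}. We approach it through complex zeros, following the method that Barvinok \cite{Ba17} developed for matrices close to the matrix of all 1s.

\subsection{Permanent of a random matrix}
Recall that
$$\per A=\sum_{\sigma\in S_n}\prod_{i=1}^n a_{i\sigma(i)}$$
for an $n\times n$ matrix $A=(a_{ij})$. We consider $A=W+\mu J$, where $\mu\in\CC$, every entry of $J$ is 1, and the entries of $W$ are independent with mean 0. We call $W$ {\it Gaussian} if its entries have density $\pi^{-1}e^{-|w|^2}$ on $\CC$. More generally, we call a complex random variable $w$ {\it sub-Gaussian} if
$$\EE w=0\qquad\text{and}\qquad\EE\exp\left(|w|^2/K^2\right)\leq2.$$
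The constant $K$ is fixed throughout. Implied constants may depend on $K$ and on every parameter declared fixed, and $n$ is assumed to be large. A number $e^{\zeta}q$ with $|\zeta|\leq\eta$ is said to approximate $q$ {\it within relative error} $\eta$. Our algorithms receive $A$ and $\mu$, and time is counted in arithmetic operations.

Aaronson and Arkhipov \cite{AA13} conjectured that approximating $\per W$ for most Gaussian $W$ is $\#P$-hard, and their argument for the hardness of boson sampling rests on this conjecture. Eldar and Mehraban \cite{EM18} found that a vanishing mean already changes the picture: they gave a quasi-polynomial algorithm for $\mu$ an inverse power of $\ln\ln n$, and asked how small the mean can be. Ji, Jin and Lu \cite{JJL21} reached an inverse power of $\ln n$. Recently, Koehler and Leung \cite{KL26} proved that for a typical Gaussian $W$ all zeros of $\mu\mapsto\per(W+\mu J)$ have modulus at most $n^{-1/3}$, up to logarithmic factors, and obtained an algorithm for larger $|\mu|$. They also showed that most of the zeros have modulus of order $n^{-1/2}$. This left the position of the outermost zero, and with it the reach of the method, undetermined between $n^{-1/2}$ and $n^{-1/3}$.

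In this paper we determine that position, including the constant, and give a polynomial time algorithm that works all the way down to it.

\begin{thm}\label{thA}
Fix $\epsilon>0$ and $a>0$. There is a deterministic algorithm running in $n^{O(1)}$ time with the following property. If $W$ is an $n\times n$ Gaussian matrix, then with probability $1-o(1)$ the algorithm approximates $\per(W+\mu J)$ within relative error $n^{-a}$ for every $\mu\in\CC$ such that
$$|\mu|\ \geq\ (1+\epsilon)\sqrt{\frac{\ln n}{n}}.$$
\end{thm}

The main ingredient is a bound on the zeros which does not require the entries to be Gaussian, or even identically distributed. Let $s(W)$ denote the largest modulus of a row sum or a column sum of $W$.

\begin{thm}\label{thB}
Fix $\epsilon>0$ and let $W$ be an $n\times n$ matrix with independent sub-Gaussian entries. Then, with probability $1-O(1/n)$, we have
\begin{equation}\label{eqrange}
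\per(W+\mu J)\ne0\qquad\text{whenever}\qquad|\mu|\ \geq\ \frac{s(W)}{n}+\epsilon\sqrt{\frac{\ln n}{n}}.
\end{equation}
\end{thm}

By the union bound, $s(W)=O(\sqrt{n\ln n})$ with probability $1-O(1/n)$. With probability $1-o(1)$ we have $s(W)\leq(1+o(1))\sqrt{n\ln n}$ for Gaussian $W$, and $s(W)\leq(1+o(1))\sqrt{2n\ln n}$ for standard real Gaussian or uniform $\pm1$ entries. In the complex Gaussian case the resulting bound cannot be improved.

\begin{thm}\label{thC}
Let $W$ be an $n\times n$ Gaussian matrix and let $\rho(W)$ be the largest modulus of a zero of $\mu\mapsto\per(W+\mu J)$. Then
$$\rho(W)\sqrt{\frac{n}{\ln n}}\ \longrightarrow\ 1\quad\text{in probability.}$$
\end{thm}

For general entries, Theorem \ref{thB} has the following algorithmic consequence.

\begin{thm}\label{thD}
Fix $\epsilon>0$ and $\delta>0$, and let $W$ be as in Theorem \ref{thB}. There is a deterministic algorithm which, with probability $1-O(1/n)$, approximates $\per(W+\mu J)$ within relative error $\eta$ for every $0<\eta<1$ and every $\mu$ in the range \eqref{eqrange}. It runs in $n^{O(\ln n-\ln\eta)}$ time, and in $(n/\eta)^{O(1)}$ time if $|\mu|\geq n^{-1/2+\delta}$.
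\end{thm}

Two ideas are taken from \cite{Ba17}. First, the logarithm of a polynomial without zeros in a disc is close, inside that disc, to a Taylor polynomial of low degree. Second, zeros can be excluded by comparing, one row at a time, the values of the polynomial on {\it all} submatrices. The second idea does not apply to a random matrix as it stands: there are exponentially many submatrices, and some of them show none of the cancellation that we need. We therefore compare {\it root mean squares} over all submatrices of a given size. Cancellation is then required only of polynomially many quadratic forms in the rows of $W$.

\section{Main results: hafnians}\label{sec2}

\subsection{Matching polynomial and hafnian}
By a {\it random symmetric matrix} we mean a complex symmetric matrix $X=(x_{ij})$ with zero diagonal whose entries above the diagonal are independent and sub-Gaussian. Some of them may vanish identically. We call $X$ Gaussian if they are all standard complex Gaussians.

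Let $X$ be of size $N\times N$. A {\it matching} is a set of pairwise disjoint pairs, called edges, in $V=\{1,\ldots,N\}$. Its {\it weight} is the product of $x_{ij}$ over its edges $\{i,j\}$. Let $M_k$ be the total weight of the matchings with $k$ edges, so that $M_0=1$, and let
$$P(z)=\sum_{k\geq0}M_kz^k,\qquad\qquad s_i=\sum_{j\in V}x_{ij}.$$
Thus $P$ is the {\it matching polynomial} \cite{HL72}, and for $N=2n$ its coefficient $M_n$ is the {\it hafnian} $\haf X$. Hafnians of random matrices take the place of permanents in Gaussian boson sampling \cite{H+17}.

We deduce Theorem \ref{thB} from the next result, which says that the small zeros of $P$ can only occur near the points $-1/s_i$.

\begin{thm}\label{thE}
Fix $B>0$ and $0<\epsilon<1$, and let $X$ be an $N\times N$ random symmetric matrix. With probability $1-O(1/N)$ we have $|P(z)|\geq2^{-N}$ for all $z\in\CC$ such that
$$|z|\ \leq\ \frac{B}{\sqrt{N\ln N}}\qquad\text{and}\qquad|1+zs_i|\ \geq\ \epsilon\quad\text{for all}\quad i\in V.$$
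\end{thm}

All results of Section \ref{sec1} carry over to hafnians.

\begin{thm}\label{thF}
Theorems \ref{thA}--\ref{thD} hold for $\haf(W+\mu J)$, where $W$ is a $2n\times2n$ random symmetric matrix (Gaussian in Theorems \ref{thA} and \ref{thC}), after the replacements
$$\frac{s(W)}{n}\ \longmapsto\ \frac{s(W)}{2n-1}\qquad\text{and}\qquad\frac{\ln n}{n}\ \longmapsto\ \frac{\ln n}{2n-1}.$$
\end{thm}

\section{Main results: multi-dimensional permanents}\label{sec3}

\subsection{Permanent of a random tensor}
For a $d$-dimensional $n\times\cdots\times n$ tensor $A$, let
$$\PER A=\sum_{\sigma_2,\ldots,\sigma_d\in S_n}\ \prod_{i=1}^na_{i\sigma_2(i)\ldots\sigma_d(i)},$$
and let $J$ denote the tensor of all 1s. Here we make no attempt to find the best constant.

\begin{thm}\label{thG}
Fix $d\geq2$. There is a constant $C=C(d,K)$ such that, if $W$ is a $d$-dimensional $n\times\cdots\times n$ tensor with independent sub-Gaussian entries, then with probability $1-O(1/n)$ we have
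$$\PER(W+\mu J)\ne0\qquad\text{whenever}\qquad|\mu|\ \geq\ C\sqrt{\frac{\ln n}{n^{d-1}}}.$$
\end{thm}

\bigskip
Section \ref{sec4} contains the proof of Theorem \ref{thG}, which shows the averaging argument in its simplest form.

Theorems \ref{thE} and \ref{thB} are proved in Section \ref{sec5}, Theorem \ref{thC} in Section \ref{sec6}, and Theorems \ref{thD} and \ref{thA} in Section \ref{sec7}. These sections treat permanents and hafnians together, so they prove Theorem \ref{thF} as well.

Section \ref{sec8} describes the limits of our results.

\section{Proof of Theorem \ref{thG}}\label{sec4}

We begin with a bound for quadratic forms that is uniform in a complex parameter. For $\xi,v\in\CC^N$ we write $\xi\cdot v=\sum_j\xi_jv_j$, and $|v|$ is the Euclidean norm.

\begin{lem}\label{lequad}
Let $\xi_1,\ldots,\xi_r\in\CC^N$ be random vectors all of whose coordinates are independent and sub-Gaussian. Let $v_\alpha(z)\in\CC^N$ be a finite family of non-random vectors whose coordinates are polynomials in $z$ of degree at most $N$. Let $Y\geq0$ be the least number such that
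$$\frac1r\sum_{i=1}^r\sum_\alpha|\xi_i\cdot v_\alpha(z)|^2\ \leq\ Y\sum_\alpha|v_\alpha(z)|^2\quad\text{for all}\quad z\in\CC.$$
Then $\EE e^{crY}\leq2^rN^{11}$, where $c=c(K)>0$ and $N$ is larger than an absolute constant.
\end{lem}
\textbf{Proof.} There is $c=c(K)>0$ such that $\EE\exp(2c|\xi_i\cdot v|^2)\leq2$ for all unit vectors $v$, see Section 2.6 of \cite{Ve18}. By diagonalization, convexity and independence,
\begin{equation}\label{eqfixedQ}
\EE\exp\Big(2c\sum_{i=1}^r\xi_i^*Q\xi_i\Big)\ \leq\ 2^r
\end{equation}
for every positive semidefinite matrix $Q$ of trace 1.

Let $\tau(z)=\sum_\alpha|v_\alpha(z)|^2$ and, where $\tau(z)>0$, let
$$Q(z)=\frac{1}{\tau(z)}\sum_\alpha\overline{v_\alpha(z)}\,v_\alpha(z)^T.$$
The real and imaginary parts of the entries of $Q(z)$ lie in $[-1,1]$ and have the form $\phi/\tau$, where $\phi$ and $\tau$ are real polynomials of degree at most $2N$ in $\Re z$ and $\Im z$. Consider $\tau$ together with the polynomials $\phi-y\tau$, where $y\in[-1,1]$ is an integer multiple of $1/(2N^2)$. These are $O(N^4)$ polynomials of degree at most $2N$ in two real variables. By Warren's bound \cite{Wa68}, \cite{PR93}, any $q$ polynomials of degree at most $\Delta$ in two variables realize $O(q^2\Delta^2)$ patterns of signs from $\{-,0,+\}$, so here there are $O(N^{10})$ patterns.

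If $z$ and $z'$ have the same pattern, with $\tau>0$, then the entries of $Q(z)-Q(z')$ have modulus at most $N^{-2}$, and hence $Q(z)\preceq Q(z')+I/N$. Choose one matrix $Q(z')$ for each such pattern and adjoin $I/N$. For the resulting family $\mathcal Q$ of at most $N^{11}$ matrices,
$$rY\ \leq\ 2\max_{Q\in\mathcal Q}\sum_{i=1}^r\xi_i^*Q\xi_i.$$
Summing \eqref{eqfixedQ} over $\mathcal Q$ completes the proof. \hfill$\square$

\medskip
The bound does not depend on the number of vectors $v_\alpha$, which will be exponentially large.

As in Section 6 of \cite{Ba17}, we pass from matchings to permanents with the help of Szeg\H{o}'s composition theorem, see Chapter IV of \cite{Ma66}.

\begin{thm}\label{thSz}
Suppose that $\sum_{k=0}^La_kz^k$ has no zeros in $|z|\leq r_1$ and that $\sum_{k=0}^L\binom Lkb_kz^k$ has no zeros in $|z|\leq r_2$. Then $\sum_{k=0}^La_kb_kz^k$ has no zeros in $|z|\leq r_1r_2$.
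\end{thm}

\subsection{Proof of Theorem \ref{thG}}
Let $V$ consist of $d$ parts of $n$ vertices each, and let $N=dn$. For a $d$-subset $e\subset V$, let $x_e$ be the corresponding entry of $W$ if $e$ meets every part, and let $x_e=0$ otherwise. For $T\subset V$, let $P_T(z)$ be the sum of $z^kx_{e_1}\cdots x_{e_k}$ over all sets $\{e_1,\ldots,e_k\}$, $k\geq0$, of pairwise disjoint $d$-subsets of $T$. For $i\in T$ we have
\begin{equation}\label{eqhyper}
P_T(z)-P_{T\setminus\{i\}}(z)=z\sum_{e:\ i\in e\subset T}x_eP_{T\setminus e}(z).
\end{equation}
Let $F_m=F_m(z)$ be the root mean square of $|P_T(z)|$ over all $m$-subsets $T$.

Fix $i$ and $m\geq d$. The polynomials $P_{T\setminus e}$ in \eqref{eqhyper} are independent of the vector $\xi=(x_e)_{e\ni i}$. We condition on them and apply Lemma \ref{lequad} with $r=1$, with $N^d$ in place of $N$, and with $\alpha$ ranging over the $m$-sets $T\ni i$. With probability $1-O(1/n)$ we have $Y\leq C_1\ln n$ for all pairs $(i,m)$, where $C_1=C_1(d,K)$. On this event we average over $i$ and use the triangle inequality, obtaining
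$$|F_m-F_{m-1}|\ \leq\ |z|\sqrt{C_1N^{d-1}\ln n}\ F_{m-d}\quad\text{for all}\quad z\in\CC\quad\text{and}\quad d\leq m\leq N.$$
Suppose that $|z|\leq t=2^{-d}(C_1N^{d-1}\ln n)^{-1/2}$. We have $F_m=1$ for $m<d$, and by induction on $m$,
$$F_m\ \geq\ F_{m-1}-2^{-d}\,2^{d-1}F_{m-1}=\frac{F_{m-1}}2.$$
Hence $|P_V(z)|=F_N>0$.

Write $P_V(z)=\sum_kM_kz^k$. Expanding the products gives
$$\PER(J+zW)=(n!)^{d-1}\sum_{k=0}^n\left(\frac{(n-k)!}{n!}\right)^{d-1}M_kz^k.$$
The polynomial $\sum_k\binom nk\frac{(n-k)!}{n!}z^k=\sum_{k\leq n}z^k/k!$ has no zeros in $|z|\leq0.27n$, see Section 6 of \cite{Ba17}. After $d-1$ applications of Theorem \ref{thSz}, we find that $\PER(J+zW)\neq0$ for $|z|\leq(0.27n)^{d-1}t$. It remains to put $z=1/\mu$. \hfill$\square$

\section{Proofs of Theorems \ref{thE} and \ref{thB}}\label{sec5}

The argument of Section \ref{sec4} loses a constant factor, because it treats every row as if it were the worst one. To avoid the loss, we separate the contribution of the row sums exactly and estimate what is left for several rows at once. The induction is replaced by a system of inequalities of Kirkwood--Salsburg type, cf.\ \cite{GK71}. Deleting a few vertices in order to gain independence is the usual device of the cavity method \cite{Ta11}.

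\subsection{Matchings that cover a given set}
Let $X$ be an $N\times N$ random symmetric matrix, and let
$$t=\frac{B}{\sqrt{N\ln N}}.$$
For disjoint $U,R\subset V$, let $h_R(U)$ be the part of the sum $P(z)$ coming from the matchings that cover every vertex of $U$ and no vertex of $R$. This is a polynomial in $z$ which does not involve the rows and columns of $X$ indexed by $R$. We abbreviate $h=h_\emptyset$, $h_i=h_{\{i\}}$ and $h_{ij}=h_{\{i,j\}}$, and write $U+j$ and $U-j$ for adding and removing an element. By inclusion--exclusion,
\begin{equation}\label{eqIE}
h_R(U)=\sum_{T\subset R}(-1)^{|T|}h(U\cup T).
\end{equation}
Note that $h(\emptyset)=P(z)$ and $h_V(\emptyset)=1$.

\begin{lem}\label{lerec}
For $i\notin U$ we have
$$(1+zs_i)\,h(U+i)=zs_i\,h(U)-z\sum_{j\notin U+i}x_{ij}h_i(U+j)+z\sum_{j\in U}x_{ij}\bigl(h_{ij}(U-j)-h_i(U)\bigr).$$
\end{lem}
\textbf{Proof.} Sorting the matchings by the partner $j$ of $i$, we get
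$$h(U+i)=z\sum_{j\notin U+i}x_{ij}h_{ij}(U)+z\sum_{j\in U}x_{ij}h_{ij}(U-j).$$
In the first sum, substitute $h_{ij}(U)=h_i(U)-h_i(U+j)$. The coefficient of $h_i(U)$ becomes $zs_i-z\sum_{j\in U}x_{ij}$. Finally, write $zs_ih_i(U)=zs_ih(U)-zs_ih(U+i)$. \hfill$\square$

\medskip
Next, we check that large matchings are negligible. Let $M_k(U)$ be the coefficient of $z^k$ in $h(U)$, so that $M_k(\emptyset)=M_k$.

\begin{lem}\label{letail}
Fix $B,\gamma,C>0$. With probability $1-O(e^{-N})$, for every $0\leq l\leq N$ the root mean square of
$$\sum_{k\geq\gamma N}|M_k(U)|\,t^k$$
over all $l$-subsets $U\subset V$ is at most $e^{-CN}$.
\end{lem}
\textbf{Proof.} The weights of distinct matchings are orthogonal random variables, $\EE|x_{ij}|^2\leq K^2$, and there are at most $N^{2k}/k!$ matchings with $k$ edges. Hence for $k\geq\gamma N$,
$$t^{2k}\,\EE|M_k(U)|^2\ \leq\ \left(\frac{eK^2N^2t^2}{k}\right)^k\ \leq\ \left(\frac{eK^2B^2}{\gamma\ln N}\right)^k.$$
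So for each $U$ the second moment of the sum is at most $\exp(-\Omega(N\ln\ln N))$. We average over $U$, and apply Markov's inequality and the union bound over $l$. \hfill$\square$

\subsection{Proof of Theorem \ref{thE}}
Let $c$ be the constant of Lemma \ref{lequad}, let $\kappa=16/c$ and let $b=B\sqrt\kappa$, so that
$$t^2N\kappa\ln N=b^2.$$
We fix, in this order, an integer $r\geq2$, a real $0<\theta\leq1/r$ and a real $0<\gamma\leq1/(4r)$ such that
\begin{equation}\label{eqconst}
\frac{2b}{\sqrt r}\leq\frac\epsilon8,\qquad7br\theta\leq\frac\epsilon8\qquad\text{and}\qquad\frac{6b\sqrt\gamma}{\theta^2}\leq\frac\epsilon8.
\end{equation}
Let $z$ satisfy the conditions of the theorem. None of the exceptional events excluded below depends on $z$.

Let $F_l$ be the root mean square of $|h(U)|$ over all $l$-subsets $U$, and let
$$\Lambda=\max_{0\leq l\leq N}\theta^{-l}F_l.$$
From \eqref{eqIE} with $R=V$ and $U=\emptyset$ we get
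$$1\ \leq\ \sum_{l=0}^N\binom NlF_l\ \leq\ (1+\theta)^N\Lambda,$$
so that $\Lambda\geq2^{-N}$. Since $F_0=|P(z)|$, it suffices to show that the maximum defining $\Lambda$ is not attained at any $l\geq1$.

A matching that covers an $l$-set has at least $l/2$ edges. Hence Lemma \ref{letail}, applied with $\gamma/2$ and a large $C$, shows that $\theta^{-l}F_l<2^{-N}$ for all $l>\gamma N$. It remains to prove that
\begin{equation}\label{eqgoal}
F_{l+1}\ \leq\ \frac12\,\theta^{l+1}\Lambda\quad\text{for}\quad0\leq l\leq\gamma N.
\end{equation}

Choose uniformly at random an $l$-set $U$, an $r$-set $R$ disjoint from $U$, and a vertex $i\in R$. We write $\|\cdot\|$ for the root mean square over this choice, with $X$ and $z$ held fixed. By Lemma \ref{lerec},
\begin{equation}\label{eqsplit}
\epsilon F_{l+1}\ \leq\ \|zs_ih(U)\|+\|zS_1\|+\|zS_2\|+\|zS_3\|+\|zS_4\|,
\end{equation}
where
\begin{align*}
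S_1&=\sum_{j\notin U\cup R}x_{ij}h_R(U+j),&
S_2&=\sum_{j\notin U\cup R}x_{ij}\bigl(h_i(U+j)-h_R(U+j)\bigr),\\
S_3&=\sum_{j\in R-i}x_{ij}h_i(U+j),&
S_4&=\sum_{j\in U}x_{ij}\bigl(h_{ij}(U-j)-h_i(U)\bigr).
\end{align*}
When an expression contains a free index $j$, the norm $\|\cdot\|$ also averages over $j$ in the range of the sum under discussion.

Let $j$ range outside $U\cup R$. If $T$ is a random subset of $R$ of a given size, then $(U+j)\cup T$ is a uniformly random set of size $l+1+|T|$. So \eqref{eqIE} gives
\begin{equation}\label{eqshift}
\|h_R(U+j)-h(U+j)\|\ \leq\ \bigl((1+\theta)^r-1\bigr)\theta^{l+1}\Lambda\ \leq\ 2r\theta\cdot\theta^{l+1}\Lambda,
\end{equation}
and the same bound holds with $h_i$ in place of $h_R$. We now estimate the terms of \eqref{eqsplit}.

\medskip
{\it The row sums.} With probability $1-O(e^{-N})$ the operator norm of $X$ is $O(\sqrt N)$, see Section 4.4 of \cite{Ve18}, and then $\sum_i|s_i|^2=O(N^2)$. Given $U$, the vertex $i$ is uniform in a set of size at least $N/2$. Therefore
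\begin{equation}\label{eqS0}
\|zs_ih(U)\|=O\bigl(t\sqrt N\bigr)F_l=o(1)\,\theta^{l+1}\Lambda.
\end{equation}

\medskip
{\it The sums $S_2$, $S_3$ and $S_4$.} Each of them has the form $S=\sum_jx_{ij}v_j$, where the polynomials $v_j$ do not involve row $i$ of $X$. For fixed $i$ and $l$, we condition on the entries outside that row and column, and apply Lemma \ref{lequad} to the single vector $(x_{ij})_{j\in V}$, with $\alpha$ ranging over all pairs $(U,R)$ with $i\in R$. With probability $1-O(1/N)$, we have $Y\leq\kappa\ln N$ in all of these $O(N^2)$ instances. Averaging over $i$, we conclude that if $S$ has $q$ terms, then
$$\|zS\|\ \leq\ b\sqrt{q/N}\ \|v_j\|.$$
For $S_2$ we have $q\leq N$, and we bound $\|v_j\|$ by \eqref{eqshift}. For $S_3$ we have $q\leq r$ and $\|v_j\|\leq2\theta^{l+1}\Lambda$ by \eqref{eqIE}. The sum $S_4$ is empty if $l=0$. Otherwise $q=l\leq\gamma N$ and, again by \eqref{eqIE},
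$$\|v_j\|\ \leq\ (F_{l-1}+2F_l+F_{l+1})+(F_l+F_{l+1})\ \leq\ 6\theta^{l-1}\Lambda.$$
Altogether,
\begin{equation}\label{eqS234}
\|zS_2\|+\|zS_3\|+\|zS_4\|\ \leq\ \left(4br\theta+o(1)+\frac{6b\sqrt\gamma}{\theta^2}\right)\theta^{l+1}\Lambda.
\end{equation}

\medskip
{\it The sum $S_1$.} Here the coefficients $h_R(U+j)$ are the same for all $i\in R$, and they are independent of the $r$ vectors $(x_{ij})_{j\notin R}$, $i\in R$. For fixed $R$ and $l$, we apply Lemma \ref{lequad} to these $r$ vectors, with $\alpha=U$, and denote the resulting variable by $Y_R$. Let $\overline Y$ be the average of $Y_R$ over all $r$-sets $R$. By convexity, $\EE e^{cr\overline Y}\leq2^rN^{11}$ as well. By Markov's inequality and the union bound, with probability $1-O(1/N)$ we have, for all $l$,
\begin{equation}\label{eqY}
\overline Y\ \leq\ \frac{\kappa\ln N}{r}\qquad\text{and}\qquad\max_RY_R\ \leq\ \kappa\ln N.
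\end{equation}
By the definition of $Y_R$,
$$\|zS_1\|\ \leq\ t\sqrt N\,\bigl\|Y_R^{1/2}\,h(U+j)\bigr\|+t\sqrt N\,\bigl\|Y_R^{1/2}\bigl(h_R(U+j)-h(U+j)\bigr)\bigr\|.$$
For a fixed $R$, the set $U+j$ is uniform among the $(l+1)$-sets disjoint from $R$. These form a fraction at least $1-r(l+1)/N\geq1/2$ of all $(l+1)$-sets, so the mean square of $|h(U+j)|$ given $R$ is at most $2F_{l+1}^2$. Hence we can use the first bound of \eqref{eqY} in the first term. In the second term we use the second bound of \eqref{eqY} and \eqref{eqshift}. This gives
\begin{equation}\label{eqS1}
\|zS_1\|\ \leq\ \left(\frac{2b}{\sqrt r}+2br\theta\right)\theta^{l+1}\Lambda.
\end{equation}

Substituting \eqref{eqS0}, \eqref{eqS234} and \eqref{eqS1} in \eqref{eqsplit} and using \eqref{eqconst}, we obtain
$$\epsilon F_{l+1}\ \leq\ \left(\frac{3\epsilon}8+o(1)\right)\theta^{l+1}\Lambda,$$
uniformly in $l$ and $z$. This proves \eqref{eqgoal}. \hfill$\square$

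\subsection{From matchings to permanents and hafnians}\label{subG}
From now on $N=2n$. In the case of the permanent we put
$$X=\begin{pmatrix}0&W\\W^T&0\end{pmatrix},\qquad\nu=n,\qquad D=n,$$
and in the case of the hafnian we put $X=W$, $\nu=n-1/2$ and $D=2n-1$. In both cases $s(W)=\max_i|s_i|$. Let
$$\lambda_k=\frac{\nu^k}{\nu(\nu-1)\cdots(\nu-k+1)}\qquad\text{and}\qquad G(z)=\sum_{k=0}^n\lambda_kM_kz^k.$$
Then $G(0)=1$ and $1\leq\lambda_k\leq(2n)^n/n!\leq6^n$. A matching with $k$ edges extends to a perfect matching in $(n-k)!$ ways in the complete bipartite graph, and in $(2n-2k-1)!!$ ways in the complete graph. Therefore, in the two respective cases,
\begin{equation}\label{eqG}
\per(W+\mu J)=n!\,\mu^nG\left(\frac1{D\mu}\right)\quad\text{and}\quad\haf(W+\mu J)=(2n-1)!!\,\mu^nG\left(\frac1{D\mu}\right).
\end{equation}

Applying Theorem \ref{thSz} in degree $n$ would cost a constant factor. The following lemma shows that in a much smaller degree it costs almost nothing.

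\begin{lem}\label{leq}
Let $0<\epsilon<1$ and $L=\lfloor\epsilon^2\nu/8\rfloor$. If $\sum_{k=0}^La_kz^k$ has no zeros in $|z|\leq r_1$, then $\sum_{k=0}^L\lambda_ka_kz^k$ has no zeros in $|z|\leq(1-\epsilon)r_1$.
\end{lem}
\textbf{Proof.} Let $q_l(z)=\sum_k\binom lk\lambda_kz^k$. By Theorem \ref{thSz}, it suffices to show that $q_L(z)\neq0$ for $|z|\leq1-\epsilon$. We have $q_0=1$, $q_1=1+z$ and
$$(\nu-l)\,q_{l+1}=\bigl(\nu(1+z)-2l\bigr)q_l+l\,q_{l-1}.$$
Indeed, on comparing the coefficients of $z^k$, this reduces to $k\binom lk=(l-k+1)\binom l{k-1}$. Now $|q_1/q_0|\geq\epsilon$, and if $|q_l/q_{l-1}|\geq\epsilon/2$ for some $1\leq l<L$, then
$$\left|\frac{q_{l+1}}{q_l}\right|\ \geq\ \epsilon-\frac{2l}\nu-\frac{2l}{\epsilon\nu}\ \geq\ \epsilon-\frac{4l}{\epsilon\nu}\ \geq\ \frac\epsilon2.$$
Hence $q_L(z)\ne0$. \hfill$\square$

\subsection{Proof of Theorem \ref{thB}}\label{subB}
We may assume that $\epsilon<1/2$. Let
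$$t_0=\frac{1-\epsilon}{\max\bigl\{s(W),\ \epsilon\sqrt{N\ln N}\bigr\}}.$$
We work on the events of Theorem \ref{thE} and Lemma \ref{letail} with $B=1/\epsilon$. If $|z|\leq t_0$ then $|1+zs_i|\geq\epsilon$ for all $i$, and so $|P(z)|\geq2^{-N}$.

Let $L$ be as in Lemma \ref{leq}, and let $P_L$ and $G_L$ consist of the terms of $P$ and $G$ of degree at most $L$. By Lemma \ref{letail} with $l=0$, for $|z|\leq t_0$ we have
$$|P(z)-P_L(z)|\leq e^{-CN}\qquad\text{and}\qquad|G(z)-G_L(z)|\leq6^ne^{-CN},$$
where $C$ is as large a constant as we wish. Hence $P_L$ has no zeros in $|z|\leq t_0$, and by Lemma \ref{leq}, the polynomial $G_L$ has no zeros in $|z|\leq(1-\epsilon)t_0$. Since $G_L(0)=1$, factoring $G_L$ shows that $|G_L(z)|\geq\epsilon^L>6^ne^{-CN}$ for $|z|\leq(1-\epsilon)^2t_0$. Consequently,
\begin{equation}\label{eqfree}
P(z)\ne0\quad\text{and}\quad G(z)\ne0\qquad\text{for}\qquad|z|\leq(1-\epsilon)^2t_0.
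\end{equation}
With probability $1-O(1/n)$ we also have $s(W)=O(\sqrt{n\ln n})$. Then, by \eqref{eqG}, every zero $\mu$ satisfies
$$|\mu|\ <\ \frac{1}{D(1-\epsilon)^2t_0}\ \leq\ \frac{s(W)}D+C'\epsilon\sqrt{\frac{\ln n}{D}},$$
where $C'$ depends only on $K$. Rescaling $\epsilon$ completes the proof. \hfill$\square$

\section{Proof of Theorem \ref{thC}}\label{sec6}

Jensen's formula is used in \cite{EM18} and \cite{KL26} to bound the number of zeros from above. We use it in the other direction, together with the following estimate. For $t>0$ and a non-zero polynomial $f(z)$, let $I(f)$ be the average of $\ln|f|$ over the circle $|z|=t$.

\begin{lem}\label{lephase}
Let $f(z;u_1,\ldots,u_m)$ be a polynomial of degree at most 1 in each $u_j$, and suppose that the coefficient $f_0(z)$ of $u_1\cdots u_m$ is not identically zero. Let $u_1,\ldots,u_m$ be independent and uniform on the unit circle. Then for every $y>0$, we have $I(f)>I(f_0)-y$ with probability at least $1-m/y^2$.
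\end{lem}
\textbf{Proof.} Let $p,q\in\CC$, not both zero, and let $u$ be uniform on the unit circle. The power series of the logarithm shows that $\ln|p+uq|$ has mean $\ln\max\{|p|,|q|\}\geq\ln|q|$ and variance at most $\sum_{k\geq1}1/(2k^2)<1$.

Let $f_j(z;u_1,\ldots,u_j)$ be the coefficient of $u_{j+1}\cdots u_m$ in $f$, regarded as a polynomial in $u_{j+1},\ldots,u_m$. Then $f_m=f$ and $f_j=p_j+u_jf_{j-1}$, where $p_j$ does not depend on $u_j$. In particular, almost surely no $f_j$ vanishes identically in $z$. Averaging over $z$, we see that, given $u_1,\ldots,u_{j-1}$, the variable $I(f_j)$ has mean at least $I(f_{j-1})$ and variance at most 1. Hence $I(f_m)-I(f_0)$ is bounded below by a sum of $m$ martingale differences, each of variance at most 1, and we apply Chebyshev's inequality. \hfill$\square$

\subsection{Proof of Theorem \ref{thC}}
We use the notation of Section \ref{subG}. Each $s_i$ is a complex Gaussian of variance $D$, so the probability that $|s_i|^2>yD$ is $e^{-y}$. Hence
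\begin{equation}\label{eqsW}
s(W)\ \leq\ (1+o(1))\sqrt{D\ln n}
\end{equation}
with probability $1-o(1)$, and the upper bound on $\rho(W)$ follows from Section \ref{subB}.

For the lower bound, fix $0<\epsilon<1/2$ and an integer $m$. By \eqref{eqG}, we need a zero of $G$ in the disc
$$|z|\ \leq\ t=\frac1{(1-2\epsilon)\sqrt{D\ln n}}.$$
Let $A\subset V$ consist of the first $\lfloor n/\ln n\rfloor$ indices, and let $\sigma_i=\sum_{j\notin A}x_{ij}$ for $i\in A$. These are independent complex Gaussians of variance $(1-o(1))D$, and each of them satisfies
\begin{equation}\label{eqheavy}
|\sigma_i|\ \geq\ (1-\epsilon)\sqrt{D\ln n}
\end{equation}
with probability $n^{-(1-\epsilon)^2-o(1)}$. So with probability $1-o(1)$ at least $m$ indices satisfy \eqref{eqheavy}. Let $H$ consist of the first $m$ of them.

With probability $1-o(1)$ we also have
\begin{equation}\label{eqcross}
\Big|\sum_{j\notin A}\prod_{i\in T}x_{ij}\Big|\ \leq\ n^{0.6}\quad\text{for all}\quad T\subset A\quad\text{with}\quad2\leq|T|\leq m.
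\end{equation}
Indeed, the terms of each sum are independent, with mean zero and bounded moments of every fixed order. So the $2p$-th moment of the sum is $O(n^p)$ for every fixed $p$, which suffices for a union bound.

Let $Q$ be the total weight of the matchings with $m$ edges that join the vertices of $H$ to vertices outside $A$. By inclusion--exclusion on coincidences among the partners, $Q$ is a linear combination, over the partitions of $H$, of products of the sums $\sum_{j\notin A}\prod_{i\in T}x_{ij}$ over the blocks $T$. The coefficients depend only on the partition, and the partition into singletons contributes $\prod_{i\in H}\sigma_i$. By \eqref{eqheavy} and \eqref{eqcross},
$$Q=\bigl(1+O(n^{-0.4})\bigr)\prod_{i\in H}\sigma_i.$$

Now, for each $i\in A$, multiply all entries $x_{ij}=x_{ji}$ with $j\notin A$ by $u_i$, where the $u_i$ are uniform on the unit circle, independent of each other and of $X$. This changes neither the distribution of $X$ nor the set $H$. Condition on the original matrix and on the $u_i$ with $i\notin H$. The polynomial $G$ of the new matrix has degree at most 1 in each $u_i$, $i\in H$, and the coefficient of $\prod_{i\in H}u_i$ is
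$$f_0(z)=\lambda_mQz^m+\text{terms of higher degree}.$$
By Jensen's formula,
$$I(f_0)\ \geq\ \ln\left(|Q|t^m\right)\ \geq\ m\ln\frac{1-\epsilon}{1-2\epsilon}-o(1)\ \geq\ \epsilon m.$$
By Lemma \ref{lephase}, we have $I(G)>0$ with probability at least $1-1/(\epsilon^2m)$. If $G$ had no zeros in $|z|\leq t$, we would have $I(G)=\ln|G(0)|=0$. Since $m$ is arbitrary, the proof is complete. \hfill$\square$

\section{Proofs of Theorems \ref{thD} and \ref{thA}}\label{sec7}

We quote the interpolation lemma from Section 7 of \cite{Ba17}.

\begin{lem}\label{letaylor}
Let $g$ be a polynomial without zeros in $|z|\leq\beta$, where $\beta>1$, and let $T_m$ be the Taylor polynomial of degree $m$ at $0$ of a branch of $\ln g$. Then
$$|\ln g(1)-T_m(1)|\ \leq\ \frac{\deg g}{(m+1)\beta^m(\beta-1)}.$$
\end{lem}

By \eqref{eqG}, our task is to approximate $\ln G(z_0)$ for $z_0=1/(D\mu)$, and we apply the lemma to $g(z)=G(z_0z)$. The first $m$ coefficients of a power series with constant term 1 and those of its logarithm can be computed from each other in $O(m^2)$ operations.

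\subsection{Proof of Theorem \ref{thD}}
We apply Theorem \ref{thB} with $\epsilon/2$. Since $s(W)=O(\sqrt{n\ln n})$ with probability $1-O(1/n)$, there is a constant $\beta>1$ such that $g$ has no zeros in $|z|\leq\beta$ for every $\mu$ in the range \eqref{eqrange}. So $m=O(\ln n-\ln\eta)$ terms suffice. If $|\mu|\geq n^{-1/2+\delta}$, we can take $\beta=n^{\delta/2}$, and then $m=O(1-\ln\eta/\ln n)$ terms suffice. In either case, we compute $M_1,\ldots,M_m$ in $n^{O(m)}$ time by listing the matchings. \hfill$\square$

\subsection{An expansion over maps}
To prove Theorem \ref{thA}, we need $O(\ln n)$ coefficients in polynomial time. We compute them approximately, starting from the coefficients of
$$\ln P(z)=\sum_{k\geq1}c_kz^k.$$
The expansion below is of a standard kind; for a related expansion of the permanent see \cite{Mc14}. For a multigraph $\Gamma$, possibly with loops, let
$$X(\Gamma)=\sum_{\phi:\,V(\Gamma)\to V}\ \prod_{\text{edges }uv\text{ of }\Gamma}x_{\phi(u)\phi(v)}.$$
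A {\it rooted map} is a connected multigraph with a cyclic order on the half-edges at each vertex and one marked half-edge, considered up to isomorphism. If it has $v$ vertices and $k$ edges, we call $p=k-v+1$ its {\it excess}.

\begin{lem}\label{lemaps}
\begin{enumerate}
\item We have
$$c_k=\frac1{2k}\sum_\Gamma(-1)^{v}X(\Gamma),$$
where $\Gamma$ ranges over the rooted maps with $k$ edges.
\item There are at most $9^k(2k)^p$ rooted maps with $k$ edges and excess $p$. Their total contribution to $c_k$ can be computed in $2^{O(k)}(kN)^{O(p+1)}$ time.
\item If $W$ is Gaussian, then $\EE|X(\Gamma)|^2\leq2^kk!\,N^{k+1-p}$ for each of these maps.
\end{enumerate}
\end{lem}
\textbf{Proof.} The number $2^kk!M_k$ is the sum of $x_{i_1i_2}\cdots x_{i_{2k-1}i_{2k}}$ over all sequences of distinct indices. The indicator that $i_1,\ldots,i_{2k}$ are distinct equals the sum of the signs of the permutations $\pi\in S_{2k}$ that leave the sequence unchanged. Hence
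$$M_k=\frac1{2^kk!}\sum_{\pi\in S_{2k}}(\operatorname{sgn}\pi)\,X(\Gamma_\pi),$$
where the vertices of $\Gamma_\pi$ are the cycles of $\pi$, and its edges are formed by the pairs of half-edges $\{1,2\},\ldots,\{2k-1,2k\}$. The summands are multiplicative over connected components. So, by the exponential formula, $c_k$ is given by the same expression restricted to connected $\Gamma_\pi$. With the half-edge 1 marked, each rooted map arises from exactly $2^{k-1}(k-1)!$ permutations, because a rooted map has no non-trivial automorphisms. Since $\operatorname{sgn}\pi=(-1)^v$, Part 1 follows.

For Part 2, choose a spanning tree of the map and walk around it, starting at the marked half-edge. For each of the $2k$ half-edges, record whether it begins the first traversal of a tree edge, begins the second traversal, or lies outside the tree. This word, together with the pairing of the $2p$ half-edges outside the tree, determines the map. There are at most $3^{2k}(2k)^p$ such codes. We can list them and remove duplicates, since a search from the marked half-edge labels a rooted map canonically. To compute $X(\Gamma)$, we fix the values of $\phi$ at the endpoints of the $p$ edges outside the tree in all possible ways, and sum over the remaining values by dynamic programming on the tree.

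For Part 3, we use Wick's formula. The expectation is a sum over the $2^kk!$ ways to pair the edges of one copy of $\Gamma$ with those of a second, conjugated copy, including the choice of orientations. Given the pairing, a non-zero term equals 1, and in such a term the function $\phi$ on the first copy determines that on the second. Hence each pairing contributes at most $N^v$. \hfill$\square$

\subsection{Proof of Theorem \ref{thA}}
Let $t=1/\bigl((1+\epsilon)\sqrt{D\ln n}\bigr)$, so that $|z_0|\leq t$. We use \eqref{eqsW} and \eqref{eqfree}, the latter with a sufficiently small constant in place of $\epsilon$. With probability $1-o(1)$, neither $P$ nor $G$ has zeros in $|z|\leq\beta t$, where $\beta=(1+\epsilon)/(1+\epsilon/2)$. On this event, the numbers $a_k=c_kt^k$ satisfy $|a_k|\leq n$, since $-kc_k$ is the sum of the $k$-th powers of the reciprocals of the at most $n$ zeros of $P$.

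By Lemma \ref{letaylor}, for some $m=O(\ln n)$ the number $T_m(1)$ is within $n^{-a}/2$ of $\ln G(z_0)$. For a given $z_0$, we can write $T_m(1)=\Phi(a_1,\ldots,a_m)$, where the polynomial $\Phi$ is evaluated as follows. Expand
$$f(z)=\exp\Big(\sum_{k=1}^ma_kz^k\Big)$$
in a power series, multiply the $k$-th coefficient by $\lambda_k$, take the logarithm up to degree $m$, and substitute $z=z_0/t$.

We claim that $\Phi$ is not too sensitive to errors in its arguments. Let $a_1,\ldots,a_m$ be arbitrary complex numbers of modulus at most $3n$, let $\omega=10^{-4}$ and let $L=\lfloor\nu/32\rfloor\geq m$. For $|z|\leq2\omega$ we have $e^{-12\omega n}\leq|f(z)|\leq e^{12\omega n}$. By Cauchy's estimate, for $|z|\leq\omega$ the terms of $f$ of degree greater than $L$ contribute at most $2^{-L}e^{12\omega n}<e^{-12\omega n}$. So the truncation of $f$ to degree $L$ has no zeros in $|z|\leq\omega$. By Lemma \ref{leq} with $\epsilon=1/2$, after its coefficients are multiplied by $\lambda_k$ it has no zeros in $|z|\leq\omega/2$. The $k$-th coefficient of its logarithm is then at most $n(2/\omega)^k$ in modulus, and so
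$$|\Phi(a_1,\ldots,a_m)|\ \leq\ mn(2/\omega)^m=n^{O(1)}.$$
By Cauchy's estimate again, the partial derivatives of $\Phi$ are bounded by $n^{O(1)}$ when all $|a_k|\leq2n$. It therefore suffices to compute each $a_k$ within an additive error $n^{-C}$, for some constant $C=C(\epsilon,a)$.

The algorithm does so by keeping, in Part 1 of Lemma \ref{lemaps}, only the maps of excess at most a constant $p_0$. Since $k\leq m=O(\ln n)$, this takes $n^{O(1)}$ time by Part 2. We have $t^2\leq2/(N\ln n)$. So by Parts 2 and 3, the expected modulus of the error in $a_k$ is at most
$$\sum_{p>p_0}9^k(2k)^p\left(\frac{4k}{\ln n}\right)^{k/2}N^{(1-p)/2}\ \leq\ n^{C'-p_0/3},$$
where $C'=C'(\epsilon,a)$ does not depend on $p_0$. We take $p_0\geq3(C+C'+1)$. By Markov's inequality, all $m$ errors are at most $n^{-C}$ with probability $1-o(1)$. This event does not depend on $\mu$, which completes the proof. \hfill$\square$

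\section{Concluding remarks}\label{sec8}

\subsection{Below the threshold}
Theorem \ref{thC} shows that $\sqrt{(\ln n)/n}$ is the exact limit for convergence of the expansion of $\ln\per(J+W/\mu)$ in powers of $1/\mu$. It is not a hardness result. Other algorithms may work for smaller means, and we make no claim about the conjecture of \cite{AA13}, which concerns $\mu=0$.

\subsection{Other distributions}
The proofs of Theorems \ref{thA} and \ref{thC} rely on the rotation invariance of the complex Gaussian. For real Gaussian or $\pm1$ entries, we obtain the upper bound $(1+o(1))\sqrt{2(\ln n)/n}$ on the zeros but no matching lower bound, and near that bound our algorithm is only quasi-polynomial.

The exponent $-1/2$ persists for the independent, identically distributed sub-exponential entries of mean 0 that are also considered in \cite{KL26}. Indeed, for a suitable constant $C$, all such entries have modulus at most $C\ln n$ with probability $1-O(1/n)$. Conditioned on this event, they are independent with a common mean $\mu_0=O(1/n)$. Applying Theorem \ref{thB} to $(W-\mu_0J)/\ln n$ shows that all zeros have modulus $O(n^{-1/2}\ln^{3/2}n)$ with probability $1-O(1/n)$.

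\end{document}
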